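\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\emphdef}[1]{\textbf{\emph{#1}}}

\title{A Polynomial-Time Approximation Scheme for\\ Directed Subset TSP in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a planar digraph with nonnegative edge costs and a set of terminals,
the directed subset traveling salesman problem asks for a cheapest closed
walk through the terminals. We give a deterministic algorithm that, for every
$\eps>0$, computes a $(1+\eps)$-approximation in time
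$n^{\mathrm{poly}(1/\eps)}$. This is the directed counterpart of Klein's
theorem on subset TSP. It also yields approximation schemes for the directed,
mixed and windy rural postman problems in planar graphs.

We cut the sphere into bricks along a cheap Eulerian mortar graph, and solve
the problem near each brick with a structure theorem and a dynamic program.
The local solutions are glued through their face potentials. Non-terminal
vertices are handled by a new light spanner, which controls directed cuts
instead of distances.
\end{abstract}

\section{Introduction}

A vehicle in a road network usually has to visit a few addresses, and is free
to use any street to get from one to the next. The corresponding optimization
problem is \emph{subset TSP}: given a graph with edge costs and a set of
terminals, find a cheapest closed walk containing all the terminals. In
general graphs the other vertices can be removed by passing to the metric
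closure. This operation destroys planarity, so in planar graphs the
non-terminal vertices are a real part of the problem.

The undirected case is well understood. Arora, Grigni, Karger, Klein and
Woloszyn~\cite{agkkw} gave an approximation scheme for planar graphs in which
every vertex is a terminal. Arbitrary terminal sets were handled eight years
later by Klein~\cite{klein}, with a spanner construction that grew into the
\emph{brick decompositions} of Borradaile, Klein and Mathieu~\cite{bkm}. The
result has since been extended to bounded genus~\cite{bdt} and to minor-free
graphs~\cite{cfkl}. All these algorithms buy a cheap set of edges and then
travel along it in both directions.

In this article, streets may be one-way, and the two directions of a street
may have different costs. This is \emphdef{directed subset TSP}. Marx,
Pilipczuk and Pilipczuk~\cite{mpp} solve it exactly in planar digraphs with
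$k$ terminals in time $2^{O(\sqrt k\log k)}n^{O(1)}$, and Marx, Salmasi and
Sidiropoulos~\cite{mss} solve it in polynomial time when the terminals are
the vertices of one face. When every vertex is a terminal, Oveis Gharan and
Saberi~\cite{ogs} obtained a ratio of $22.5(1+1/n)$ in planar digraphs; see
\cite{es,mss} for other topological classes. For arbitrary terminals, the
best guarantees we know of are those for the general asymmetric TSP. The first
constant ratio is due to Svensson, Tarnawski and V\'egh~\cite{stv}; it was
lowered by Traub and Vygen~\cite{tv} and brought below $15$ by
Vygen~\cite{vygen}, and further improvements are being announced~\cite{hy}.
To our knowledge, it was open whether Klein's theorem extends to digraphs.
The usual linear relaxation cannot settle this on its own, since the examples
with integrality gap tending to $2$ are planar~\cite{cgk,ogs}.

\paragraph{Our results.}
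We show that it does extend. Running times omit a factor polynomial in the
bit size of the costs.

\begin{theorem}\label{T:main}
Let $G$ be a planar digraph of size $n$ with nonnegative edge costs, and let
$T$ be a set of terminals. For every $\eps>0$, a closed walk through $T$ of
cost at most $1+\eps$ times the optimum can be computed deterministically in
time $n^{\mathrm{poly}(1/\eps)}$.
\end{theorem}

In the \emph{windy rural postman problem}, a graph has one-way edges and
two-way edges with direction-dependent costs, and a closed walk must traverse
a prescribed subset of the edges. It contains the directed and mixed rural
postman problems.

\begin{corollary}\label{C:postman}
The windy rural postman problem has a polynomial-time approximation scheme in
planar graphs.
\end{corollary}

\paragraph{Our techniques.}
Our approach loosely resembles the scheme of Cohen-Addad and de Mesmay~\cite{cm} for
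the shortest cut graph of a surface. They pay for a mortar graph that cuts the
surface into bricks, prove a structure theorem showing that a near-optimal
solution is simple with respect to the bricks, and find it by dynamic
programming over regions bounded by short closed curves. We keep this terminology,
but their use of edge contraction is not available to us: buying an edge does
not let us cross it backwards. Instead, we view a closed walk as a
circulation, hence as a potential on the faces, and we measure distances in
the \emph{dual} graph, with flow values as lengths. Level lines of potentials
are directed cycles, and they form our mortar. The steps are as follows.
\begin{enumerate}
\item A structure theorem shows that, inside a ball of the dual, every tour
can be replaced by one of bounded radius. A dynamic program optimizes over
such tours.
\item Using the dynamic program as a separation oracle, we find a fractional
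solution $y$ that, in every ball, nearly dominates an average of tours.
\item In each brick we sample a few of these tours and interleave their
potentials. The result coincides with a single tour around most faces, yet it
stays close to the potential of $y$. So adjacent bricks can be glued with a
small amount of mortar.
\item Connectivity may fail along the seams. We restore it at a cost that is
local to the seams.
\end{enumerate}

The main difficulty is in the last step. Multiplying the flow near a seam by
a constant is too expensive, because this flow has to be returned along
cycles that may be very long. We show that cuts crossed in an alternating
pattern can be repaired almost for free, and that the remaining cuts are never
lost. The latter claim needs a spanner. A fractional solution may spread a
unit of flow over arbitrarily many paths through non-terminal vertices, and we
need a light subgraph that reproduces its directed cuts. The thin trees
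of~\cite{ogs}, which require every cut to be large, do not provide one.

Several ingredients come from earlier work. The lattice of planar circulations
was studied by Khuller, Naor and Klein~\cite{knk}. Step~2 is an instance of
the round-or-cut method, see~\cite{ass}. The dynamic program searches an
exponential neighborhood of a known tour, in the tradition of~\cite{dw}.
Contracting strong components so as to leave an acyclic problem is an idea
from~\cite{fss,svensson}. The spanner relies on weak coloring
numbers~\cite{wcol}, whose usefulness for graph metrics was shown by Bourneuf
and Pilipczuk~\cite{bp}.

\paragraph{Organization of the paper.}
Section~\ref{S:prelim} introduces potentials and the mortar graph, and
Section~\ref{S:struc} proves the structure theorem. The algorithm is given in
Section~\ref{S:algo}. It calls on the dynamic program of Section~\ref{S:dp},
and on the spanner and the repair procedure of Section~\ref{S:repair}.

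\section{Preliminaries}\label{S:prelim}

We may assume that $G=(V,E)$ is strongly connected, loopless and embedded on
the sphere, that $|T|\ge2$, that the costs $c_e$ are integers, and that the
optimum $\OPT$ is at least $1$. We take $1/\eps$ to be an integer, at least
$4$, and aim for a ratio of $1+O(\eps)$. For $x\in\mathbb R^E$ we write
$c(x)=\sum_e c_ex_e$. Inequalities between vectors are coordinatewise.

\paragraph{Flows and potentials.}
The dual $D$ has the faces of $G$ as vertices and $E$ as edge set. The edge
$e$ goes in $D$ from the face $e^-$ on its right to the face $e^+$ on its
left. Walks, paths and cycles of $D$ may traverse edges forwards or backwards.
A \emphdef{potential} is a real function $\varphi$ on the faces, and we put
$\partial\varphi(e)=\varphi(e^+)-\varphi(e^-)$. The circulations of $G$ are
exactly the vectors $\partial\varphi$. A \emphdef{flow} is a nonnegative
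circulation, and $\varphi$ is \emphdef{monotone} if $\partial\varphi\ge0$. We
denote by $\pi_x$ a potential of the flow $x$.

Sums, minima, maxima and integer parts of monotone potentials are monotone. If
$\theta$ is uniform in $[0,1)$, the \emphdef{rounding}
$\lfloor\varphi+\theta\rfloor$ satisfies
$\E\,\partial\lfloor\varphi+\theta\rfloor=\partial\varphi$. It has only
polynomially many outcomes, so the cheapest one can be found.

A flow $x$ gives lengths to the edges of $D$. We write $x(P)$ for the length
of a walk $P$, $d_x$ for the distance, and $B_x(f,r)$ for the closed ball. For
a walk $P$ from $a$ to $b$,
\begin{equation}\label{E:length}
x(P)=\pi_x(b)-\pi_x(a)+2\,(\text{length of the edges traversed backwards}).
\end{equation}
Also $|\pi_x(a)-\pi_x(b)|\le d_x(a,b)$. If $h$ is $1$-Lipschitz for $d_x$,
then $\pi_x+h$ and $\pi_x-h$ are monotone.

\paragraph{Tours and lenses.}
Fix a terminal $t_0$ and, for each other terminal, an undirected path of $G$
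joining it to $t_0$. The \emphdef{signature} of a walk of $D$ records the
parity of the number of edges it uses from each of these paths. A closed walk
is \emphdef{essential} if its signature is nonzero; this does not depend on
the chosen paths. A cycle is essential exactly when it has terminals on both
sides, and every essential closed walk contains an essential cycle.

A flow $x$ is \emphdef{feasible} if $x(C)\ge2$ for every essential cycle $C$.
Equivalently, at least one unit of flow leaves every vertex set that separates
$T$. A \emphdef{tour} is an integral feasible flow. Thus an integral flow is a
tour if and only if it vanishes on no essential cycle, that is, if and only if
one component of its support contains $T$. An Euler tour of this component
solves our problem. These notions also make sense in a connected subgraph $H$
of $D$, where a flow is a nonnegative vector $\partial\varphi$ on the edges of
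$H$. The restriction of a tour to $H$ is a tour of $H$.

A walk is \emphdef{$x$-monotone} if $x_e=0$ for every edge $e$ that it
traverses backwards. An \emphdef{$x$-lens} from $a$ to $b$ is a pair of
$x$-monotone walks from $a$ to $b$ that together form an essential closed walk.

\paragraph{Mortar graph and bricks.}
Let $Z$ be an integral flow. We call the edges with $Z_e>0$ \emphdef{mortar
edges} and the others \emphdef{inner edges}. A \emphdef{brick} of $Z$ is a
connected component of $D$ after the mortar edges are deleted. The bricks
correspond to the faces of the support of $Z$; they may have holes.

We use the decomposition theorem of Klein, Plotkin and Rao~\cite{kpr} in the
following standard form. It is obtained by trying two offsets in each of their
constantly many rounds; see also~\cite{filtser}.

\begin{theorem}[\cite{kpr}]\label{T:kpr}
There are integers $k$ and $\beta_0$ with the following property. Given a
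planar graph with nonnegative edge lengths and $t>0$, one can compute in
polynomial time $k$ partitions of its vertices such that any two vertices in a
common part are at distance at most $\beta_0t$, and every ball of radius $t$
is contained in a part of one of the partitions.
\end{theorem}

\begin{theorem}\label{T:mortar}
There is an integer $\beta$ such that, given a flow $x$ and a scale
$\Delta>0$, one can compute in polynomial time an integral flow
$Z=\partial\zeta$, with $\zeta$ integral, such that:
\begin{enumerate}
\item $c(Z)\le\beta\,c(x)/\Delta$;
\item any two faces in the same brick are at $d_x$-distance at most $\Delta$;
\item $|\zeta-\beta\pi_x/\Delta|\le\beta$ everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{T:kpr} to $D$ with lengths $x$ and $t=\Delta/\beta_0$. Let
$h_j(g)$ be the minimum of $t$ and the distance from $g$ to the complement of
its part in the $j$th partition. This function is $1$-Lipschitz. Put
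$\beta=4k\beta_0$ and
\[
\zeta=\sum_{j=1}^k\Big(\big\lfloor 2(\pi_x+h_j)/t+\theta\big\rfloor+
\big\lfloor 2(\pi_x-h_j)/t+\theta\big\rfloor\Big).
\]
The third property is immediate, and the first holds for the best $\theta$.
All $2k$ terms are monotone, so each is constant on a brick $Q$. Hence $\pi_x$
and every $h_j$ vary by less than $t/2$ on $Q$, and the edges inside $Q$ have
length less than $t/2$. Take $g\in Q$ and $j$ with $h_j(g)=t$. Then $h_j>t/2$
on $Q$, so no edge inside $Q$ leaves the part of $g$. Thus $Q$ is contained in
this part.
\end{proof}

We call $Z$ the \emphdef{mortar of $x$ at scale $\Delta$}. Inner edges have
$x_e\le\Delta$ by the second property, and mortar edges have
$x_e\le3\Delta Z_e$ by the third. Therefore
\begin{equation}\label{E:compare}
d_x\le4\Delta\,(d_Z+1).
\end{equation}

\begin{corollary}\label{C:A}
A tour $A$ with $c(A)\le2\beta\,\OPT$ can be computed in polynomial time.
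\end{corollary}

\begin{proof}
Let $x$ be a cheapest feasible flow, found by linear programming, and let $A$
be its mortar at scale $1/2$. Join one face of a brick to all the others by
shortest paths. Modulo $2$, a cycle inside the brick is then a sum of closed
walks of length at most $3/2$, none of which is essential.
\end{proof}

\section{Structure Theorem}\label{S:struc}

In this section we show that any tour can be given bounded radius, by
replacing it with a reference tour far from the center. The loss is bounded by
an affine function of the original tour, which will let us use the bound as a
cutting plane.

Let $H$ be a connected subgraph of $D$, let $f$ be a vertex of $H$, let $A$ be
a tour of $H$, and let $\Delta\ge1$ be an integer. Suppose that for every
vertex $g$ we are given a path $P_g$ of $H$ from $f$ to $g$ with
$A(P_g)\le\Delta$. Distances in this section are taken in $H$. Put
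$b=10/\eps$, $K=240b^2\Delta$, and
\[
\Lambda(x)_e=\Big(1+\frac6b\Big)x_e+\frac6bA_e+
\frac{A_e}{2b\Delta}\big(x(P_{e^+})+x(P_{e^-})\big).
\]
The map $\Lambda$ is affine with nonnegative coefficients, and
\begin{equation}\label{E:lambda}
\Lambda(x)\le x+\eps(x+A)\qquad\text{if $x\ge 0$ and $x(P_g)\le4\Delta$ for all $g$.}
\end{equation}

\begin{theorem}\label{T:struc}
For every tour $X$ of $H$, one can compute in polynomial time a distribution
on tours $S$ of $H$ such that $\E\,S\le\Lambda(X)$, and such that every $S$ in
its support satisfies $d_{A+S}(f,g)\le K$ for all $g$.
\end{theorem}

\begin{proof}
We normalize $\pi_A$ and $\pi_X$ to vanish at $f$, so $|\pi_A|\le\Delta$. Let
$t=8\Delta$ and $R=bt$. Let $\xi$ be $\pi_X$ truncated to $[-R,R]$, and put
$w=A+\partial\xi$, $\pi_w=\pi_A+\xi$ and $d=d_w(f,\cdot)$. The functions
$u=d+\pi_w$ and $v=d-\pi_w$ take values in $[0,2d]$ and are nondecreasing along
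shortest paths from $f$. Moreover $u$ and $-v$ are monotone, and
$\partial u-\partial v=2w$. For $\theta$ uniform in $[0,1)$, define
\[
U=\lfloor u/b+\theta\rfloor,\quad V=\lfloor v/b+\theta\rfloor,\quad
\hat U=\min(U,t),\quad\hat V=\min(V,t),
\]
\[
\varphi_1=\min(\xi+U,\,3R),\quad
\varphi_2=\max(\pi_A+\hat U,\,t-\Delta),\quad
\varphi_3=\min(\pi_A-\hat V,\,\Delta-t).
\]
Let $\varphi=\varphi_1+\varphi_2+\varphi_3+\hat U-\hat V$ and
$S=\partial\varphi$. The five terms are integral and monotone.

We first check that $S$ is a tour. If it vanishes on an essential cycle $C$,
all five terms are constant on $C$. If $\hat U=t$ on $C$, then
$\varphi_2=\pi_A+t$ there, which is not constant because $A$ is a tour. The
case $\hat V=t$ is excluded in the same way by $\varphi_3$. Otherwise $u,v<R$
on $C$, so $|\xi|\le d<R$. Then $\xi=\pi_X$ and $\varphi_1=\pi_X+\hat U$ on
$C$, which is not constant either.

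We next bound $\E\,S$. If $U(e^+)\le6\Delta$, then $\varphi_2(e^+)$ has the
least possible value $t-\Delta$, so $\partial\varphi_2(e)=0$. Likewise
$\partial\varphi_3(e)=0$ if $V(e^-)\le6\Delta$. Hence
\[
S_e\le X_e+3\,\partial U(e)-2\,\partial V(e)
+A_e\big(\one[U(e^+)>6\Delta]+\one[V(e^-)>6\Delta]\big).
\]
The expectation of $3\,\partial U-2\,\partial V$ is at most
$6w/b\le6(X+A)/b$. If $U(g)$ or $V(g)$ exceeds $6\Delta$, then
$3b\Delta<d(g)\le\Delta+X(P_g)$, so $X(P_g)>2b\Delta$. This gives
$\E\,S\le\Lambda(X)$.

Finally we bound the radius. Call $g$ \emph{near} if $d(g)<5bR$. Along a
$w$-shortest path $P$ from $f$ to $g$, the functions $U$ and $V$ are
nondecreasing, so
\[
(A+S)(P)\le3w(P)+3U(g)+2V(g)\le4d(g)+5.
\]
This is at most $20bR+5$ if $g$ is near. At a vertex that is not near,
$|\pi_w|\le2R$ gives $U,V\ge4R$, so $\varphi=3R+2\pi_A$. Thus $S=2A$ on edges
with no near endpoint. On every edge, $S$ is at most the oscillation of
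$\varphi$, which is at most $4R+4\Delta+2t\le6R$. From an arbitrary $g$,
follow $P_g$ towards $f$ up to the first near vertex, and then follow a
$w$-shortest path. The total $(A+S)$-length is at most
$3\Delta+6R+20bR+5\le30bR=K$.
\end{proof}

\section{Algorithm}\label{S:algo}

The algorithm uses three more results, proved in Sections~\ref{S:dp}
and~\ref{S:repair}. The first is the dynamic program.

\begin{theorem}\label{T:dp}
Let $H$ be a connected subgraph of $D$, $f$ a vertex of $H$, $A$ a tour of
$H$, and $K\ge 1$ an integer with $d_A(f,\cdot)\le K$ in $H$. There is a set
$\mathcal F$ of tours of $H$, with entries at most $n$, such that:
\begin{enumerate}
\item every tour $S$ with $d_{A+S}(f,\cdot)\le K$ in $H$ dominates a member of
$\mathcal F$;
\item any nonnegative linear function can be minimized over $\mathcal F$ in
time $n^{O(K)}$.
\end{enumerate}
\end{theorem}

The second is the spanner.

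\begin{theorem}\label{T:spanner}
Let $x$ be a flow with $x(C)\ge2+2\eps$ for every essential cycle $C$. One can
compute in polynomial time a tour $N$ with $c(N)=O(\eps^{-4})\,c(x)$ such that
every $N$-lens from $a$ to $b$ satisfies $\pi_x(b)-\pi_x(a)\ge1$.
\end{theorem}

The third turns a flow that meets every lens into a tour.

\begin{theorem}\label{T:repair}
For every $\eta\in(0,1)$ there are positive integers $r=O(\eta^{-2})$ and
$C_\eta=O(\eta^{-1})$ with the following property. Let $w$ be a tour, and let
$\Phi$ be an integral flow that is supported within the support of $w$ and
vanishes on no $w$-lens. Call a face $g$ \emphdef{exposed} if $B_w(g,r)$
contains an essential cycle on which $\Phi$ vanishes. One can compute in
polynomial time a tour of cost at most
\[
c(\Phi)+\eta\,c(w)+C_\eta\sum_{e:\ e^+\text{ or }e^-\text{ is exposed}}c_ew_e.
\]
\end{theorem}

From now on, $A$ is the tour of Corollary~\ref{C:A}. For a flow $y$ we write
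\[
\bar y=y+A,\qquad y^+=y+4\eps\bar y\le2\bar y .
\]
The integer $\Delta$ will be chosen later, and $K=\kappa\Delta$ with
$\kappa=24000\,\eps^{-2}$, as in Section~\ref{S:struc}. It is important that
$\kappa$ does not depend on $\Delta$.

\subsection{A fractional solution that is locally an average of tours}

\begin{proposition}\label{P:local}
In time $n^{O(K)}$ one can compute a feasible flow $y$ with
$c(y)\le(1+\eps)\OPT$ and, for every face $f$, a distribution $\mu_f$ on tours
of the subgraph $H_f$ of $D$ induced by $B_{\bar y}(f,\Delta)$, such that:
\begin{enumerate}
\item the mean of $\mu_f$ is at most $y^+$ on $H_f$;
\item $\mu_f$ has support of polynomial size, and each tour in the support has
an integral potential with values in $[-K,K]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an integer guess $\lambda$ for $\OPT$. Given a circulation $y$, we either
accept it or find a linear inequality that $y$ violates and that holds for
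every flow of cost at most $\lambda+\eps$ dominating a tour. We first test
nonnegativity, feasibility and $c(y)\le\lambda+\eps$.

Then we consider each face $f$. Let $P_g$ be a $\bar y$-shortest path from $f$
to $g$. It lies in $H_f$ and $\bar y(P_g)\le\Delta$, so the setting of
Section~\ref{S:struc} applies. Let $\mathcal F$ be given by
Theorem~\ref{T:dp}, and let $y_1=y+\eps\bar y$, restricted to $H_f$. By the
equivalence of optimization and separation~\cite[Chapter~6]{gls}, in time
$n^{O(K)}$ we reach one of two outcomes.

In the first, we obtain a convex combination of polynomially many members of
$\mathcal F$ that is at most $y_1$. We apply Theorem~\ref{T:struc} to each
member, and let $\mu_f$ be the resulting mixture. The radius bound confines
the potentials to $[-K,K]$. By~\eqref{E:lambda}, the mean of $\mu_f$ is at
most $\Lambda(y_1)\le y_1+\eps(y_1+A)\le y^+$.

In the second, we obtain a linear function $c'\ge0$ whose minimum $z$ over
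$\mathcal F$ exceeds $c'(y_1)$. By Theorems~\ref{T:struc} and~\ref{T:dp},
every tour $X$ satisfies $c'(\Lambda(X))\ge z$, and so does every vector
dominating a tour. But $c'(\Lambda(y))\le c'(y_1)<z$ by~\eqref{E:lambda}. This
is the required inequality.

We run the central-cut ellipsoid method~\cite[Theorem~3.2.1]{gls} with this
oracle, in the space of potentials vanishing at a fixed face. Let $X^*$ be an
optimal tour; we may assume that its entries are at most $n$. If
$\lambda\ge\OPT$, no inequality cuts the set of flows that dominate $X^*$ and
cost at most $\lambda+\eps$. Since $G$ has a strictly positive circulation,
this set contains a ball near $X^*$ whose radius has polynomial bit size. So
some $y$ is accepted within polynomially many steps. Binary search then finds
a successful guess $\lambda\le\OPT$.
\end{proof}

\subsection{Interleaving potentials}

The average of $m$ integral potentials is not integral. The next lemma gives a
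substitute that follows one potential at a time while remaining close to the
average. For positive integers $m,M$ and $1\le j\le m$, define on $\Z^m$
\[
F_j(q)=\max\Big\{\min_i\,(q_i+Ma_i)\ :\ a\in\Z^m,\ \sum_ia_i=j-1\Big\}.
\]

\begin{lemma}\label{L:fold}
\begin{enumerate}
\item $F_j$ is nondecreasing in each coordinate, and
$F_j(q+(1,\dots,1))=F_j(q)+1$.
\item $\sum_jF_j(q)=\sum_iq_i$, and $|F_j(q)-\frac1m\sum_iq_i|\le M$.
\item Let $\mathcal Q\subseteq\Z^m$ be a set on which each difference
$q_i-q_k$, $i\ne k$, stays strictly between two consecutive multiples of $M$.
Then there is an index $i$ such that $F_j(q)-q_i$ is constant on $\mathcal Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear. Choose $a$ with $\sum_ia_i=0$ such that the numbers
$q_i+Ma_i$, sorted as $t_1\le\dots\le t_m$, satisfy $t_m-t_1\le M$. A choice
minimizing the sum of their squares has this property. Raising
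$t_1,\dots,t_{j-1}$ by $M$ shows that $F_j(q)\ge t_j$. To get a minimum above
$t_j$, one must raise all of $t_1,\dots,t_j$ and lower none of the others,
which makes $\sum_ia_i\ge j$. So $F_j(q)=t_j$, and the second claim follows.
On $\mathcal Q$, the same $a$ and the same sorted order work for all $q$,
which proves the third.
\end{proof}

\subsection{Gluing the bricks}

The construction depends on integers $m$ and $M$. We put $J=6M$ and
$\Delta=\beta J/\eps$. The ratio $\nu=J/K=\eps/(\beta\kappa)$ depends only on
$\eps$. The algorithm is the following.

\begin{enumerate}
\item Compute $y$ and the distributions $\mu_f$ by Proposition~\ref{P:local}.
Compute the mortar $Z=\partial\zeta$ of $\bar y$ at scale $\Delta$, the
spanner $N$ of $y^+$, and a rounding $p_0$ of $\pi_{y^+}$ with
$c(\partial p_0)\le c(y^+)$.

\item In each brick $Q$ of $Z$, pick a face $f$, so that $Q$ lies in $H_f$.
Let $\chi_1,\dots,\chi_m$ be the potentials, with values in $[-K,K]$, of $m$
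independent samples of $\mu_f$. The potential $\pi_{y^+}-\E\chi_1$ is
monotone. Let $\rho$ be its cheapest rounding on $Q$, and define
$p_i=\chi_i+\rho$ on $Q$ for $1\le i\le m$.

\item In each brick, choose $\sigma\in\{0,\dots,M-1\}^m$ and
$j\in\{1,\dots,m\}$ uniformly at random. Put $q_i=p_i+\sigma_i$ and
\[
\varphi=\operatorname{median}\big(p_0-J,\ F_j(q_1,\dots,q_m),\ p_0+J\big).
\]
The potentials $p_i$ and $\varphi$ are now defined on all faces.

\item Apply Theorem~\ref{T:repair} to
\[
\Phi=\partial\varphi+(2J+1)Z,\qquad
w=N+\partial p_0+\sum_{i=1}^m(\partial p_i+7KZ).
\]
\end{enumerate}

Inside a brick, $p_i$ is monotone and $\partial p_i$ dominates the tour
$\partial\chi_i$. The expected cost of $\partial p_i$ on the inner edges is at
most the cost of $y^+$ on these edges. We also have $|\E p_i-p_0|\le2$ and
$|p_i-p_0|\le3K$. It follows that, on a mortar edge,
\begin{equation}\label{E:wall}
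1\le\Phi_e\le y^+_e+(4J+2)Z_e,\qquad
K\le\partial p_i(e)+7KZ_e\le\partial p_0(e)+13KZ_e .
\end{equation}
So $\Phi$ and $w$ are integral flows, $w$ dominates the tour $N$, and $\Phi$
is supported within the support of $w$.

\begin{lemma}\label{L:lens}
The flow $\Phi$ vanishes on no $w$-lens.
\end{lemma}

\begin{proof}
Suppose it vanishes on a $w$-lens from $a$ to $b$. The lens uses no mortar
edge, so it lies in one brick. It is also an $N$-lens, so
$\pi_{y^+}(b)\ge\pi_{y^+}(a)+1$ and hence $p_0(b)\ge p_0(a)+1$. For $i\ge1$,
the potential $p_i$ is nondecreasing along both walks, because
$\partial p_i\le w$ in the brick. It is not constant on them, because
$\partial p_i$ dominates a tour. Hence $p_i(b)\ge p_i(a)+1$. By
Lemma~\ref{L:fold}(1), $\varphi(b)\ge\varphi(a)+1$, a contradiction.
\end{proof}

Let $\bar\Phi$ and $\bar w$ agree with $\Phi$ and $w$ on the inner edges. On
the mortar edges, let them be the deterministic upper bounds obtained
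from~\eqref{E:wall}. Since $Kc(Z)\le\kappa\beta\,c(\bar y)$, there is a number
$1\le\gamma=O(\eps^{-4})$, independent of $m$ and $M$, with
\begin{equation}\label{E:w}
\E\,c(\bar w)\le\gamma m\,c(\bar y).
\end{equation}

We can now fix the parameters. Let $\eta=\eps/(\gamma m)$, let $r$ and
$C_\eta$ be given by Theorem~\ref{T:repair}, and let
$\delta=\eps/(2\gamma mC_\eta)$. Since $1/\delta$ is polynomial in $m$ and
$1/\eps$, there is an $m=\mathrm{poly}(1/\eps)$ with $m\ge16/\nu$ and
$2\exp(-m\nu^2/32)\le\delta/2$. We then choose $M=\mathrm{poly}(1/\eps)$ with
$M\ge\max(r,3)$ and $m^2(2r+1)/M\le\delta/2$. Thus $K=\mathrm{poly}(1/\eps)$.

Call a face $g$ \emphdef{bad} if $|\frac1m\sum_{i=1}^mp_i(g)-p_0(g)|>J/2$, or
if some $q_i(g)-q_k(g)$ with $i\ne k$ is within $r$ of a multiple of $M$.

\begin{lemma}\label{L:bad}
A face $g$ that is not bad is not exposed, and satisfies
$\varphi(g)=F_j(q(g))$. Every face is bad with probability at most $\delta$,
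even after conditioning on any one sample $\chi_i$ of its brick.
\end{lemma}

\begin{proof}
Mortar edges have $w_e\ge K>r$, so $B_w(g,r)$ lies in the brick of $g$.
Between $g$ and any other face of this ball, the absolute changes of
$p_0,\dots,p_m$ add up to at most $r$. If $g$ is not bad, then
$|F_j(q)-p_0|\le J/2+2M+r\le J$ on the ball, so $\varphi=F_j(q)$ there. By
Lemma~\ref{L:fold}(3), $\varphi-p_i$ is constant on the ball for some $i\ge1$.
Thus $\Phi$ dominates a tour on the ball, and $g$ is not exposed.

The second condition in the definition of badness has probability at most
$m^2(2r+1)/M$ over the choice of $\sigma$. The first implies that
\[
\Big|\sum_{k\ne i}\big(\chi_k(g)-\E\chi_k(g)\big)\Big|\ge mJ/2-2m-2K\ge mJ/4 .
\]
By Hoeffding's inequality this has probability at most $2\exp(-m\nu^2/32)$,
whatever the value of $\chi_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
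By Lemmas~\ref{L:lens} and~\ref{L:bad}, the algorithm returns a tour of cost
at most
\[
\Omega=c(\bar\Phi)+\eta\,c(\bar w)+
C_\eta\sum_ec_e\bar w_e\big(\one[e^+\text{ is bad}]+\one[e^-\text{ is bad}]\big).
\]
On an inner edge,
$\Phi_e\le\partial F_j(q)(e)+\partial p_0(e)\,\one[e^+\text{ or }e^-\text{ is bad}]$.
By Lemma~\ref{L:fold}(2), the average of $\partial F_j(q)$ over $j$ is
$\frac1m\sum_{i=1}^m\partial p_i$. Together with~\eqref{E:wall}, this gives
\[
\E\,c(\bar\Phi)\le(1+2\delta)\,c(y^+)+(4J+2)\,c(Z)\le c(y)+14\eps\,c(\bar y).
\]
By~\eqref{E:w}, the second term of $\Omega$ has expectation at most
$\eps\,c(\bar y)$. Each $\bar w_e$ is a sum of nonnegative terms that depend
on at most one sample. So by Lemma~\ref{L:bad}, the third term has expectation
at most $2\delta C_\eta\gamma m\,c(\bar y)=\eps\,c(\bar y)$. Since
$c(\bar y)\le(2\beta+2)\OPT$, we obtain $\E\,\Omega\le(1+O(\eps))\OPT$.

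To remove the randomness, observe that $\Omega$ is a constant plus one term
per brick, which depends only on the choices made in that brick. A brick has
$n^{O(m)}M^m$ possible choices, and we take the best one. The total running
time is $n^{\mathrm{poly}(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:postman}]
Subdivide each required one-way edge with a terminal. Cut each required
two-way edge into $k=1+1/\eps$ pieces that share its two costs equally, and
make all $k+1$ vertices terminals. Replace two-way edges by pairs of opposite
edges. Every postman walk gives a tour of the same cost.

Conversely, consider a closed walk through the terminals and a subdivided
two-way edge. The net flow is the same on all its pieces. If it is nonzero, we
keep that many full traversals and discard the rest. If it is zero, every used
piece is used in both directions, and by connectivity at most one piece is
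unused. We then traverse the edge once in each direction, which multiplies its
cost by at most $k/(k-1)=1+\eps$.
\end{proof}

\section{Computing tours for bounded radius}\label{S:dp}

We now prove Theorem~\ref{T:dp}. There may be exponentially many short cycles
in $H$, since they can wander among non-terminal vertices. We therefore keep
only the set of terminals that a cycle encloses, and describe this set by
means of the reference tour.

Let $G_H$ be the plane dual of $H$. It is obtained from $G$ by contracting the
edges outside $H$, and its terminals are the images of $T$. If it has only one
terminal, we take $\mathcal F=\{0\}$. Otherwise, triangulate $H$ by adding a
vertex in each face, with an edge directed to it from every corner. Call the
result $H^+$. In the dual of $H^+$, every vertex of $G_H$ has become a
directed cycle of triangles. We represent each terminal by one of its
triangles.

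Let $S$ be a tour of $H$ whose potential, normalized at $f$, lies in $[-K,K]$.
Giving potential $K+1$ to the new vertices extends $S$ to a flow $S^+$ that is
positive on all the new edges. So one component of its support contains all
the terminals. Take an Euler tour of this component, and let $O_S$ be the
cyclic order in which it first visits the terminals. The number of
\emph{changes} of a set $Y$ of terminals in a cyclic order is the number of
consecutive pairs with exactly one member in $Y$. If $Y$ is the set of
terminals on one side of a cycle $C$ of $H^+$, then $Y$ has at most $S^+(C)$
changes in $O_S$.

We compute $O_A$ and put $L=30K$. A cyclic order $O$ is \emphdef{decomposable}
if the terminals are the leaves of a rooted binary tree in which the leaf set
of every subtree has at most $L$ changes in $O$ and at most $L$ changes in
$O_A$.

\begin{lemma}\label{L:decomp}
If $d_{A+S}(f,\cdot)\le K$, then $O_S$ is decomposable.
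\end{lemma}

\begin{proof}
For the lengths $A^++S^+$, new edges have length at most $4K+2$, so every
vertex of $H^+$ is within $7K$ of $f$. Lengths are potential differences, so
every edge has length at most $14K$. Hence the fundamental cycles of a
shortest path tree rooted at $f$ have length at most $28K$.

The edges outside this tree form a spanning tree on the triangles, which we
root at a leaf. Every triangle has at most two children, and the descendants
of a non-root triangle form one side of a fundamental cycle. For each triangle
we first merge the sets of its children, and then add the triangle itself.
Restricting to terminals gives a binary tree whose sets have at most $28K+2$
changes in both orders.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dp}]
Let $\mathcal F$ consist of the flows obtained by taking a decomposable order
and joining consecutive terminals by simple directed paths of $G_H$. The first
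property follows from Lemma~\ref{L:decomp}.

For the second, let $c'\ge0$, and consider the complete digraph on the
terminals with the shortest path distances of $G_H$ for $c'$. A state consists
of a set $Y$ with at most $L$ changes in $O_A$, and a list of at most $L/2$
ordered pairs of terminals of $Y$. There are $n^{O(K)}$ states. For each
state, we compute the cheapest system of disjoint paths that covers $Y$, has
the listed endpoints, and can be built as follows. If $|Y|=1$, it is the
trivial path. Otherwise, it is obtained from the systems of two states whose
sets partition $Y$, by adding edges that join ends of paths to starts of
paths. Whether such a merge is valid depends only on the states and the added
edges, and there are $L^{O(L)}$ ways to add them. In the last merge, the added
edges close a single cycle. The cycles built in this way are exactly the
decomposable orders, so this minimizes $c'$ over $\mathcal F$ in time
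$n^{O(K)}$.
\end{proof}

\section{Restoring connectivity}\label{S:repair}

It remains to prove Theorems~\ref{T:spanner} and~\ref{T:repair}.

\subsection{A spanner for lenses}

An $N$-monotone walk may traverse many edges backwards, provided that $N$ does
not use them. The spanner ensures that such a walk can be replaced by one with
the same signature and very small backward $x$-length.

Given a linear order on the vertices of a graph, a vertex $Y$ is \emph{weakly
$h$-reachable} from $Y'$ if it is the smallest vertex of some path from $Y'$
to $Y$ with at most $h$ edges.

\begin{theorem}[\cite{wcol}]\label{T:wcol}
For every planar graph and every $h$, one can compute in polynomial time an
order in which at most $\binom{h+2}{2}(2h+1)$ vertices are weakly
$h$-reachable from any vertex.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:spanner}]
Write $\pi=\pi_x$ and $\tau=\eps/10$, and let $Z=\partial\zeta$ be the mortar
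of $x$ at scale $\tau$. Contracting its bricks in $D$ gives a planar graph. We
order the bricks by Theorem~\ref{T:wcol} with $h=\beta/\tau+2\beta$, and let
$\omega=O(\eps^{-3})$ be the resulting bound. The \emph{domain} of a brick $Y$
is the union of the bricks from which $Y$ is weakly $h$-reachable. Every face
lies in at most $\omega$ domains.

Let $\theta$ be uniform in $[0,\tau]$. Let $U_Y$ be the set of faces that can
be reached from $Y$ by a walk inside the domain of $Y$ whose backward edges
have total $x$-length at most $\theta$. Let $V_Y$ be the set of faces from
which $Y$ can be reached by such a walk. Define
\[
N=\partial\Big(\sum_Y(\one_{U_Y}-\one_{V_Y})\Big)+(2\omega+1)Z .
\]
On a mortar edge, $1\le N_e\le(4\omega+1)Z_e$. An inner edge $e$ is either
inside the domain of $Y$ or disjoint from it. In the first case,
$\partial\one_{U_Y}(e)$ and $-\partial\one_{V_Y}(e)$ lie in $\{0,1\}$, and
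each equals $1$ with probability at most $x_e/\tau$. Thus $N$ is an integral
flow, and $c(N)=O(\omega/\tau)\,c(x)$ for the best $\theta$. Moreover, an edge
with $N_e=0$ is an inner edge, and it has both ends or neither end in each
$U_Y$ and each $V_Y$.

Let $P$ be an $N$-monotone walk from $a$ to $b$, and suppose that
$R=\pi(b)-\pi(a)<1$. We claim that some walk from $a$ to $b$ has the same
signature as $P$ and length at most $R+8\tau$.

The potential $\zeta$ is nondecreasing along $P$. By
Theorem~\ref{T:mortar}(3), all faces $g$ of $P$ satisfy
$\pi(a)-2\tau\le\pi(g)\le\pi(b)+2\tau$, and $P$ crosses at most
$\zeta(b)-\zeta(a)\le h$ mortar edges. Let $Y$ be the smallest brick met by
$P$, and let $g_0$ be a face of $P$ in $Y$. Then $P$ lies in the domain of
$Y$. Inside this domain, neither a forward edge nor an edge with $N_e=0$
leaves $U_Y$. So the faces $g_0,g_1,\dots,g_k=b$ that $P$ visits from $g_0$
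onwards all belong to $U_Y$.

Since any two faces of $Y$ are within distance $\tau$, there is a walk $W_i$
from $g_0$ to $g_i$ of backward length at most $2\tau$; we take $W_0$ trivial.
By~\eqref{E:length}, $x(W_i)\le R+8\tau$. Extend $W_i$ by the next edge of
$P$. If this edge is traversed backwards, it is an inner edge, of length at
most $\tau$. So the extended walk has length at most $R+10\tau$. With
$W_{i+1}$ it forms a closed walk of length at most $2R+18\tau<2+2\eps$, which
is therefore not essential. By induction, $W_k$ has the same signature as the
part of $P$ from $g_0$ to $b$.

The symmetric argument with $V_Y$ treats the part of $P$ from $a$ to $g_0$.
The concatenation of the two walks has backward length at most $4\tau$, and
the claim follows from~\eqref{E:length}.

If an $N$-lens from $a$ to $b$ had $R<1$, applying the claim to its two walks
would give an essential closed walk of length at most $2R+16\tau<2+2\eps$.
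This is impossible. Finally, an essential cycle on which $N$ vanishes would be
a lens with $a=b$, so $N$ is a tour.
\end{proof}

\subsection{Covering saddles}

A vertex of a plane digraph is a \emphdef{saddle} if it has four edges that,
in cyclic order, alternately enter and leave it. In an acyclic digraph, all
the saddles can be covered at once by a flow with a very small potential.

\begin{lemma}\label{L:saddle}
Let $\Gamma$ be a strongly connected plane digraph with a vertex $p$ such that
$\Gamma-p$ is acyclic. One can compute in polynomial time a monotone potential
$\psi$ with values in $\{-1,0,1\}$ such that $\partial\psi$ passes through
every saddle other than $p$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has an edge. Replace $p$ by a small cycle, the
\emph{rim}, with one vertex for each edge end at $p$. Give each rim edge
capacity $1$ in both directions. Split each saddle $v\ne p$ into an edge
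$v_{\rm in}v_{\rm out}$ with lower bound $1$. All edges outside the rim have
infinite capacity.

We verify Hoffman's condition for the existence of an integral
circulation~\cite[Section~11.2]{schrijver}. Let $U$ be a vertex set that no
edge of infinite capacity leaves. Let $\mathcal A$ be the set of saddles with
$v_{\rm out}\in U$ and $v_{\rm in}\notin U$, and let $k$ be the number of rim
edges with exactly one end in $U$. We must show that $|\mathcal A|\le k$.

Assume $\mathcal A\neq\emptyset$. Color the vertices outside $\mathcal A$ red
if they are in $U$, and blue otherwise. Edges leaving a red vertex or a vertex
of $\mathcal A$ lead to red vertices, except on the rim. Similarly, edges
entering a blue vertex or a vertex of $\mathcal A$ come from blue vertices.
Choose an outgoing edge at each red vertex off the rim, and an incoming edge
at each blue vertex off the rim. By acyclicity, the chosen edges form trees
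rooted on the rim. Contract these trees and the monochromatic rim edges. The
rim becomes a cycle with $k\ge2$ vertices, and each $v\in\mathcal A$ has four
edges to it, whose ends are alternately red and blue.

These four ends are distinct. Indeed, if the two red ends coincided, the two
edges to them would form a closed curve separating the blue ends, whereas the
rim minus one vertex is connected. The same holds with the colors exchanged.
We obtain a simple bipartite planar graph with $|\mathcal A|+k$ vertices and
$4|\mathcal A|$ edges. So $4|\mathcal A|\le2(|\mathcal A|+k)$, as required.

Take the circulation, undo the splitting of the saddles, and let $\psi$ be the
potential that vanishes on the new face bounded by the rim. Then $|\psi|\le1$
on the faces incident with $p$. The dual of $\Gamma$ is acyclic, so every face
lies on a directed dual path from a source to a sink. Sources and sinks are
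bounded by directed closed walks, hence are incident with $p$. By
monotonicity, $|\psi|\le1$ everywhere.
\end{proof}

\subsection{Repairing the bricks}

\begin{proof}[Proof of Theorem~\ref{T:repair}]
Let $G'$ be the component of the support of $w$ that contains $T$. It is
strongly connected, and $w\ge1$ on all its edges. The restrictions of $w$ and
$\Phi$ to $G'$ are flows. Inside a face of $G'$, the faces of $G$ that touch
its boundary are joined in $D$ by edges with $w_e=0$. So every walk in the
dual of $G'$ lifts to a walk of $D$ by inserting such edges. Lifting preserves
$w$-length and $w$-monotonicity. It also preserves essentiality, since the
paths defining signatures can be chosen in $G'$. We may therefore work in
$G'$.

Put $s=\lceil7\beta/\eta\rceil$, $\ell=2s+2$, $r=4s(\ell+1)$ and
$C_\eta=4\ell+2$. Let $Z$ be the mortar of $w$ at scale $s$, so
$7c(Z)\le\eta\,c(w)$. Call a brick \emph{open} if it contains an essential
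cycle on which $\Phi$ vanishes.

\medskip\noindent\emph{The digraph of a brick.}
A \emph{blob} is a component of the spanning subgraph of $G'$ formed by the
mortar edges; it may be a single vertex. We view a brick as an open region of
the sphere. The incidence graph of blobs and bricks is a tree, which we root
at the blob containing $t_0$. Thus every brick $Q$ has a parent blob, and
every other blob incident with $Q$ has $Q$ as its parent.

Each component of the complement of $Q$ contains exactly one blob incident
with $Q$; we call it the \emph{hole} of this blob. Collapsing each hole to a
point gives a strongly connected plane digraph $G_Q$. Its vertices are the
blobs incident with $Q$, its edges are the inner edges of $Q$, and its faces
are the faces of $G'$ in $Q$. Let $p$ be the parent blob.

Let $Q$ be open, and let $W$ be a strong component of $G_Q-p$. Call the face
of $G_Q[W]$ containing $p$ its \emph{outer} face. A vertex inside another face
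would have paths to and from $p$, both meeting $W$, and so would belong to
$W$. Hence the other faces of $G_Q[W]$ are faces of $G_Q$.

\medskip\noindent\emph{Buying the strong components.}
We construct an integral flow $\xi_W$ that is positive on the edges of
$G_Q[W]$. The dual of $G_Q[W]$ is acyclic. Let $h$ assign to each of its
vertices the number of edges of a longest directed path ending there. Such a
path visits the outer face at most once. Each of its edges between two other
faces raises $\pi_w$ by at least $1$, and $\pi_w$ varies by at most $s$ on
$Q$. Hence $0\le h\le\ell$.

We must also carry the flow $\partial h$ through the blobs. For a blob
$Y\in W$, let $\pi_Y$ be the potential of $Z$ on the faces of $Y$ that
vanishes on the face containing $Q$. Let $d_Y$ be the distance from this face
in the dual of $Y$, with lengths $Z$. Put
\[
h_Y=\pi_Y+\operatorname{sign}(\pi_Y)\max(\ell-d_Y,0).
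\]
We define a potential on the faces of $G'$ as follows. In the hole of a blob
$Y\in W$ we use $h_Y$. Elsewhere we use the value of $h$ on the face of
$G_Q[W]$ in which we lie. Let $\xi_W$ be the corresponding circulation.

It vanishes outside $G_Q[W]$ and the blobs of $W$, and it lies in $[1,\ell]$
on the edges of $G_Q[W]$. Now let $e$ be an edge of a blob $Y\in W$. Since $Z$
is a circulation, the two sides of $e$ are distinct faces of $Y$. If both are
in the hole, then $\xi_W(e)\ge0$, because $\operatorname{sign}(\pi_Y)$ is
monotone and $\max(\ell-d_Y,0)$ changes by at most $Z_e$ across $e$.
Otherwise, one side is in $Q$, where the potential lies in $[0,\ell]$. On the
other side $|\pi_Y|=Z_e$ and $d_Y\le Z_e$. So there $h_Y\ge\ell$ if this side
is $e^+$, and $h_Y\le-\ell$ if it is $e^-$. Again $\xi_W(e)\ge0$.

In all cases $\xi_W(e)\le Z_e+2\ell$, and $\xi_W(e)=Z_e$ unless $d_Y<\ell$ on
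a side of $e$. Every face of $Y$ contains exactly one brick incident with $Y$.
So in the exceptional case a face $g$ of $G'$ incident with $e$ is within
$d_Z$-distance $\ell$ of $Q$. By~\eqref{E:compare}, $Q\subseteq B_w(g,r)$, and
$g$ is exposed. The faces of $Q$ are exposed as well.

\medskip\noindent\emph{Connecting the strong components.}
In $G_Q$, collapse each strong component $W$ to a point, together with its
faces other than the outer one. This gives a strongly connected plane digraph
$\Gamma_Q$ in which $\Gamma_Q-p$ is acyclic. Let $\psi_Q$ be the potential of
Lemma~\ref{L:saddle}, extended by $0$ to all other faces of $G'$. Then
$\partial\psi_Q\ge0$ on the edges of $\Gamma_Q$, and
$|\partial\psi_Q|\le1$ on the edges of each $G_Q[W]$. On a mortar edge,
$|\sum_Q\partial\psi_Q|\le2$. Define
\[
S=\Phi+3Z+\sum_{Q\text{ open}}\Big(\partial\psi_Q+2\sum_W\xi_W\Big).
\]
This is an integral flow that dominates $\Phi+Z$. For every open brick $Q$, it
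is positive on the edges of each $G_Q[W]$ and dominates $\partial\psi_Q$ on
$\Gamma_Q$. The flows $\xi_W$ have disjoint supports. So the bounds above give
$S_e\le\Phi_e+7Z_e$ on edges with no exposed side, and
$S_e\le\Phi_e+7Z_e+C_\eta$ on the others. Since $w\ge1$ on $G'$, this is the
claimed bound on the cost.

Suppose that $S$ vanishes on an essential cycle. The cycle avoids the mortar,
so it lies in a brick $Q$, and $Q$ is open. The hole of $p$ contains $t_0$.
Hence the cycle separates $p$, in $G_Q$, from a blob whose hole contains a
terminal. Let $W$ be the strong component of this blob.

We claim that $S$ passes through the vertex $W$ of $\Gamma_Q$. If $W$ is a
saddle, then $\partial\psi_Q$ does. Otherwise, the edges entering $W$ are
consecutive around it, and so are the edges leaving it. The closed dual walk
around $W$ then consists of two directed walks with the same endpoints, and it
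separates a terminal from $t_0$. It is thus a $w$-lens, and $\Phi$ does not
vanish on it.

The restriction of $S$ to $\Gamma_Q$ is a circulation and $\Gamma_Q-p$ is
acyclic, so the support of $S$ contains a path from $W$ to $p$. It also
contains all the edges inside the strong components. Hence it joins our blob
to $p$ in $G_Q$, and so crosses the cycle. This contradiction shows that $S$
is a tour.
\end{proof}

\paragraph{Open problems.}
The exponent of our running time depends on $\eps$, and we do not know whether
time $f(\eps)\,n^{O(1)}$ is achievable, as it is in undirected planar graphs.
It would also be interesting to extend Theorem~\ref{T:main}, with arbitrary
terminals, to surfaces of higher genus. There, face potentials are only
defined after cutting the surface into a disk.

\end{document}
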